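\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{hz}{Theorem (Huang--Zhang \cite{HZ})}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\def\e{\epsilon}
\def\R{\mathbb R}
\def\HH{\mathbb H}
\def\PP{\mathbb P}
\def\E{\mathbb E}
\def\A{\mathcal A}
\def\Y{\mathcal Y}
\def\im{\operatorname{Im}}
\def\re{\operatorname{Re}}
\def\dist{\operatorname{dist}}

\begin{document}
\title{Edge Limits of Decaying Partitions\\ with an Arbitrary Initial Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about the rows of a large Young diagram which loses its boxes one at a time. Jeong and Sodin \cite{JS} proved that, if the diagram is initially Plancherel distributed, the finite-dimensional marginals of its first rows converge to those of the Airy$_2$ line ensemble. Their theorem is also a case of an earlier one of Borodin and Olshanski \cite{BO}.

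We extend it in three directions. The initial diagram is arbitrary, so the results cover uniformly random standard tableaux of any shape. The dynamics carries a Jack parameter, and the limit is the Airy$_\beta$ line ensemble with any $\beta>0$. The convergence is locally uniform in time. For the first rows we find a necessary and sufficient condition for convergence. We also give a sufficient condition on the other arcs of the frozen boundary.

\subsection{Partitions, their decay, and the limiting ensemble}

\subsubsection{Kerov's function}
Fix $\alpha>0$ and set $\beta=2/\alpha$. For a partition $\lambda\vdash n$, let
\[ y_i=\alpha\lambda_i-i,\qquad S=\bigcup_{i\ge1}[y_i,y_i+1],\qquad
F(z)=F_\lambda(z)=(z+l)\prod_{i=1}^l\frac{z-y_i-1}{z-y_i}, \]
where $l$ is any integer not smaller than the number of rows. The intervals forming $S$ have disjoint interiors, $F>0$ on $\R\setminus S$, and
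\begin{equation}\label{log}
\frac{F'(z)}{F(z)}=\int_S\frac{dx}{(z-x)^2},\qquad
\arg F(z)=\int_S\frac{\im z\,dx}{|z-x|^2}\quad(z\notin\R).
\end{equation}
In particular, $F$ preserves the upper half-plane $\HH$. Removal of a corner from row $i$ multiplies $F(z)$ by
\begin{equation}\label{remove}
1+\frac{\alpha}{(z-y_i+\alpha)(z-y_i-1)} .
\end{equation}
Since $F_\varnothing(z)=z$, it follows that
\begin{equation}\label{pf}
F(z)=z-\sum_i\frac{r_i}{z-y_i},\qquad r_i\ge0,\qquad\sum_i r_i=\alpha n .
\end{equation}
Here $r_i>0$ exactly when row $i$ ends in a corner.

\subsubsection{Decay}
Let $\Lambda(0)=\lambda,\Lambda(1),\dots,\Lambda(n)=\varnothing$ be the Markov chain which removes the corner of row $i$ with probability $r_i/\sum_j r_j$, computed from the current diagram. We put $\Lambda(k)=\lambda$ for $k<0$ and $\Lambda(k)=\varnothing$ for $k>n$.

Kerov \cite{K2} showed that these are the cotransition probabilities of the Young graph with Jack multiplicities. Thus one step takes the Jack--Plancherel measure
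\[ \PP_n^\alpha(\lambda)=\frac{\alpha^n n!}{\prod_{\square\in\lambda}(\alpha\,\mathrm{arm}(\square)+\mathrm{leg}(\square)+1)(\alpha\,\mathrm{arm}(\square)+\mathrm{leg}(\square)+\alpha)} \]
to $\PP_{n-1}^\alpha$. For $\alpha=1$ the transition probability is $\dim(\lambda-\square)/\dim\lambda$, as in \cite{JS}, and the trajectory is a uniform standard tableau of shape $\lambda$.

\subsubsection{The Airy$_\beta$ line ensemble}
The ensemble $\A^\beta=(\A_1(s)\ge\A_2(s)\ge\cdots)_{s\in\R}$ is the limit of $N^{1/6}\ell_j(sN^{-1/3})-2N^{2/3}$, where $\ell_1\ge\dots\ge\ell_N$ is the stationary Dyson Brownian motion
\[ d\ell_j=\sqrt{2/\beta}\,db_j+\sum_{i\ne j}\frac{ds}{\ell_j-\ell_i}-\frac{\ell_j}2\,ds ; \]
see \cite{GXZ,HZ}. It is continuous and stationary, and $\A_1(s)$ has the Tracy--Widom$_\beta$ law. For $\beta=2$, the substitution $s=2\tau$ gives the ensemble in \cite{JS}. We write $x\Rightarrow\A^\beta$ for joint convergence in distribution of any finite number of lines, uniformly on compact time intervals.

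\subsection{The main statements}

Consider any sequence of partitions $\lambda\vdash n$, $n\to\infty$, and of points $u\in\R\setminus S$ with $F''(u)\ne0$. The dependence on $n$ is suppressed. Evaluating $F=F_\lambda$ and its derivatives at $u$, define
\begin{gather*}
t=\frac1{F'},\qquad L=\frac F{F'},\qquad \sigma=\Big(-\frac{2F}{F''}\Big)^{1/3},\qquad \e=\frac\sigma L,\qquad V=\sigma\e,\\
D=\frac{\dist(u,S)}{|\sigma|},\qquad \Theta=\frac{\sigma^4F'''}{F}.
\end{gather*}
The cube root is real, so $\sigma$ and $\e$ may be negative. As $u$ varies, the point $(u-L,t)$ traces the envelope of the lines $z=u-\tau F(u)$, which plays the role of the frozen boundary.

Let $i_0=\#\{i:y_i>u\}$. Set $i(j)=i_0+j$ if $\sigma>0$, and $i(j)=i_0+1-j$ if $\sigma<0$. The rescaled rows are
\begin{equation}\label{scale}
x_j(s)=\e\big(\alpha\Lambda_{i(j)}(k(s))-i_0-u+L\big)+\frac s\e+\frac{s^2}4,\qquad
k(s)=\big\lfloor nt(1+s/V)\big\rfloor ,
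\end{equation}
with $x_j=-\infty$ if $i(j)\le0$.

The first rows correspond to $u>\alpha\lambda_1$. In this case $\sigma>0$ and $i(j)=j$, and each $t$ between $1/F'(\alpha\lambda_1)$ and $1$ arises from exactly one $u$.

\begin{theorem}\label{t1}
Let $\alpha>0$ and $u>\alpha\lambda_1$. Then $x\Rightarrow\A^{2/\alpha}$ if and only if
\[ D^3=\frac{(u-\alpha\lambda_1)^3\,|F''(u)|}{2F(u)}\longrightarrow\infty . \]
\end{theorem}

No limit shape is assumed, and the fraction $t$ of removed boxes may tend to $0$ or to $1$. The condition is of Lindeberg type: it says that no single row makes a visible contribution to $F$ near $u$.

Now let $\Lambda^m(k)\vdash m-k$, $-\infty<k\le m$, be the decay chain with Jack--Plancherel marginals.

\begin{corollary}\label{cor}
For every $\alpha>0$, with $k=\lfloor s\,\alpha^{-1/6}m^{5/6}\rfloor$,
\[ \Big((\alpha m)^{-1/6}\big(\alpha\Lambda^m_j(k)-2\sqrt{\alpha(m-k)}\big)\Big)_{j\ge1,\,s\in\R}\Rightarrow\A^{2/\alpha},\qquad m\to\infty . \]
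\end{corollary}

The case $\alpha=1$ is the main theorem of \cite{JS}, in the functional form proposed at the end of that paper. Our second theorem allows any $u\notin S$.

\begin{theorem}\label{t2}
Let $\alpha>0$. If
\begin{equation}\tag{H}\label{H}
D\to\infty\quad\text{and}\quad\Theta\to0,
\end{equation}
then $x\Rightarrow\A^{2/\alpha}$.
\end{theorem}

The second condition keeps us away from the cusps of the boundary, where $F''=0$. If $u>\alpha\lambda_1$, then $F'''\le3|F''|/\dist(u,S)$ by \eqref{pf}, and therefore
\begin{equation}\label{theta}
\Theta\le6/D .
\end{equation}
Hence Theorem~\ref{t2} contains the sufficiency part of Theorem~\ref{t1}.

By \eqref{remove}, the conjugate diagram with parameter $1/\alpha$ has the function $-\alpha^{-1}F(-\alpha z)$, and it decays by the same rule. So Theorem~\ref{t2} also covers the points $u$ in the interior of $S$. There the lines are formed by columns, and the limit is $\A^{2\alpha}$.

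\begin{example}
Suppose that $n^{-1/2}F(n^{1/2}z)\to f(z)$ in $\HH$, as is the case for diagrams with a limit shape, and that $n^{-1/2}S$ avoids a fixed neighborhood of $u_0$. Take $u=u_0\sqrt n$. If $f''(u_0)\ne0$, then $|\sigma|\asymp n^{1/3}$, $D\ge cn^{1/6}$ and $\Theta=O(n^{-1/6})$. Thus \eqref{H} holds.
\end{example}

\begin{example}
For $\alpha=1$ and the $a\times a$ square, $F(z)=z-a^2/z$. For $u>a$, the number of remaining boxes is $m=n(1-t)=a^4/(u^2+a^2)$, and
\[ D^3=\frac{a^2(u-a)^2}{u^2(u+a)} . \]
The condition of Theorem~\ref{t1} becomes $m\to\infty$ and $n/2-m\gg n^{3/4}$.
\end{example}

\subsubsection{Earlier work}
For $\alpha=1$, uniform convergence in the Poissonized Plancherel model is due to Dauvergne, Nica and Vir\'ag \cite{DNV}. For tableaux of a fixed shape, Marchal \cite{Ma} found one-point Tracy--Widom fluctuations along the sides of a square. Borga, Boutillier, F\'eray and M\'eliot \cite{BBFM} obtained limit surfaces and bulk limits for more general shapes.

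For general $\alpha$, Guionnet and Huang \cite{GH} proved the one-time version of Corollary~\ref{cor} when $\beta\ge1$. Xu \cite{Xu} recently proved convergence of multi-time edge moments for a class of Jack processes with all $\beta>0$, and identified the limit at equal times when $\beta\ge1$. The work closest to ours in method is that of Huang, Xu and Xu \cite{HXX}, discussed in Section~\ref{s:rm}. As far as we know, Theorems~\ref{t1} and~\ref{t2} are new even for $\alpha=1$.

\subsubsection{Strategy of the proof}
A rescaled version $Y$ of $F$ solves the Burgers equation up to a small noise. For $\alpha=1$, the noiseless evolution goes back to Kerov \cite{K1} and Biane \cite{Bi}. We follow $Y$ along its own random characteristics, a device used for random matrices by von Soosten and Warzel \cite{vSW}. The limit is identified by a theorem of Huang and Zhang \cite{HZ}.

The main point is to control the characteristics with no information on the shape. We track $Y$ and three of its derivatives along a single \emph{real} characteristic. An elementary inequality (Lemma~\ref{l:dist}) shows that bounds on these derivatives keep the rows away from the characteristic. This in turn bounds the noise in the derivatives. The resulting errors are integrable over all past times, so the estimates are uniform in the initial diagram.

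\subsubsection{Plan of the paper}
Section~\ref{s:rm} recalls what we need from random matrix theory. In Section~\ref{s:red} we deduce Theorem~\ref{t2} and Corollary~\ref{cor} from Proposition~\ref{prop}, which is proved in Section~\ref{s:tech}. Section~\ref{s:nec} completes the proof of Theorem~\ref{t1}. The constants $C,c,R_0$ depend only on $\alpha$ unless stated otherwise.

\section{Parallel results in random matrix theory}\label{s:rm}

\subsection{Evolution of poles}
A Nevanlinna function is a holomorphic map $\HH\to\HH\cup\R$, extended to the lower half-plane by reflection. Its spectral measure is the measure on $\R$ in its integral representation. We use the topology of locally uniform convergence, which implies vague convergence of spectral measures. The functions with $|Y(i)|\le H$ form a compact set, and $|Y'(w)|\le\im Y(w)/\im w$.

The edge limit of the Stieltjes transform of Dyson Brownian motion is characterized as follows.

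\begin{hz}
Let $(\Y_s)_{s\in\R}$ be a continuous process of Nevanlinna functions whose spectral measures are locally finite sums of unit atoms. Assume the following.
\begin{enumerate}
\item[(i)] There are $\mathfrak d>0$, times $s_j\to-\infty$, and a tight family of random numbers $C_j$, such that the poles of $\Y_{s_j}$ are at most $C_j$ and
\[ |\Y_{s_j}(w)-\sqrt w|\le\frac{C_j(\im\sqrt w)^{1-\mathfrak d}}{\im w}
\qquad\text{for }\ \im w\ge C_j\sqrt{1+\max(\re w,0)} . \]
\item[(ii)] For $w,w'\notin\R$,
\begin{align*}
d\Y_s(w)&=\Big(\Y_s\Y_s'+\frac{2-\beta}{2\beta}\Y_s''-\frac12\Big)(w)\,ds+d\mathcal M_s(w),\\
d\langle\mathcal M(w),\mathcal M(w')\rangle_s&=\frac2\beta\,\partial_w\partial_{w'}\frac{\Y_s(w)-\Y_s(w')}{w-w'}\,ds ,
\end{align*}
where the $\mathcal M(w)$ are continuous martingales in a common filtration, and the case $w=w'$ is understood as a limit.
\end{enumerate}
Then the poles of $\Y_s$, listed in decreasing order with multiplicities, form a line ensemble with the law of $\A^\beta$.
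\end{hz}

\subsection{Out of equilibrium}
Huang, Xu and Xu \cite{HXX} combine this theorem with estimates along deterministic characteristics. They prove convergence of the top particles to $\A^\beta$ for Dyson Brownian motion, corners processes, and a class of $n$-particle discrete chains. Their hypotheses include a limiting density with a regular square-root edge and a macroscopic observation time. The chain $\Lambda$ is not among their models. Our Section~\ref{s:red} follows the same general scheme, while the estimates of Section~\ref{s:tech} make no such regularity assumptions.

\section{The rescaled function and the proof of Theorem~\ref{t2}}\label{s:red}

\subsection{The parameters}
Write $d=\dist(u,S)$. By \eqref{log} and \eqref{pf}, at the point $u$,
\[ \frac{F'}F\le\frac2d,\qquad\frac F{|\sigma|^3}=\frac{|F''|}2\le\frac{F'-1}d,\qquad F'-1\le\frac{\alpha n}{d^2}. \]
These give, respectively, the first three of the inequalities
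\begin{equation}\label{par}
|\e|\le\frac2D,\qquad V(1-t)\ge D,\qquad\frac{V^2(1-t)}{nt}\le\frac{\alpha\e^2}{D^2},\qquad\frac V{nt}\le\frac{\alpha\e^2}{D^3}.
\end{equation}
The fourth follows from the second and the third. In particular, \eqref{H} implies $\e\to0$ and $V\to\infty$.

\subsection{Continuous time}
Take $n$ independent uniform points of $[0,1]$, independent of $\Lambda$, and let $N_\tau$ count those in $[0,\tau]$. In the process $\Lambda(N_\tau)$, row $i$ loses a box at rate $r_i/(\alpha(1-\tau))$. Change the variables by
\[ \tau=\tau(s)=t\Big(1+\frac sV\Big),\qquad z=u-L+\frac w\e-\frac s{\e^2}. \]
The process starts at $s=-V$, and by \eqref{par} it is defined at least for $s<D$. Let $\hat y_i(s)$ and $\hat S_s$ be the images in the $w$ variable of the points $y_i$ and the set $S$ of $\Lambda(N_\tau)$. Put
\[ W_s(w)=\frac{F_{\Lambda(N_\tau)}(z)}{(1-\tau)F(u)},\qquad Y_s(w)=\frac{W_s(w)-1}\e . \]
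Since $d\tau/ds=1/(\e^2F(u))$, formula \eqref{pf} gives
\[ Y_s(w)=\mathrm{const}_s+\gamma_sw+\int\frac{\mu_s(dy)}{y-w},\qquad
\gamma_s=\frac{d\tau/ds}{1-\tau},\qquad\mu_s=\sum_i\frac{r_i\,\delta_{\hat y_i}}{(1-\tau)F(u)} . \]
Thus $Y_s$ is a Nevanlinna function, for either sign of $\e$. By \eqref{remove}, an atom $y$ of $\mu_s$ jumps by $-\alpha\e$ at rate $\mu_s(\{y\})/(\alpha\e^2)$, and then
\begin{equation}\label{jump}
\Delta Y(w)=\alpha\e\,W(w)J(w-y),\qquad J(x)=\frac1{(x+\alpha\e)(x-\e)} .
\end{equation}
Between the jumps, $\partial_sY=(\gamma_sW-Y')/\e$. The jumps add $\e^{-1}W\int J(w-y)\mu_s(dy)$ to the drift, and $Y'=\gamma_s+\int(w-y)^{-2}\mu_s(dy)$. Hence
\begin{equation}\label{sde}
dY=(YY'+B)\,ds+dM,\qquad B(w)=W(w)\int K(w-y)\,\mu_s(dy),
\end{equation}
where $M$ is the compensated sum of the jumps \eqref{jump}, and
\[ K(x)=\frac{J(x)-x^{-2}}\e=\frac{(1-\alpha)x+\alpha\e}{x^2(x+\alpha\e)(x-\e)} . \]
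The predictable bracket is
\begin{equation}\label{br}
d\langle M(w),M(w')\rangle=\alpha W(w)W(w')\int J(w-y)J(w'-y)\,\mu_s(dy)\,ds .
\end{equation}

We shall use Freedman's inequality \cite{Fr}, in continuous time \cite[Appendix B]{SW}. If a real martingale starts at $0$, has jumps at most $\delta$ in size, and has predictable bracket at most $b$, then
\begin{equation}\label{free}
\PP\big(\sup|M|\ge x\big)\le2\exp\Big(-\frac{x^2}{2b+2\delta x}\Big).
\end{equation}

\subsection{Characteristics}
The \emph{characteristic with label} $\xi\in\mathbb C$ is the continuous adapted solution of
\[ \frac{dw_s}{ds}=-Y_s(w_s),\qquad w_{-V}=V\xi . \]
Write $Z_s=w_s+sY_s(w_s)$. To aim at a time $s_0$ other than $0$, we use the shifted process
\begin{equation}\label{gal}
Y^{[s_0]}_s(w)=Y_{s_0+s}\Big(w-\frac{s_0^2}4-\frac{ss_0}2\Big)-\frac{s_0}2 .
\end{equation}
This substitution maps characteristics to characteristics. We give the label $\xi$ to the image of the characteristic of $Y$ with label $\xi+s_0/2$.

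\begin{proposition}\label{prop}
Assume \eqref{H}, and fix $R\ge R_0$ and a label as below. For large $n$, each of the following holds with probability at least $1-Ce^{-c\sqrt R}$.
\begin{enumerate}
\item[(a)] For a real label $\xi\in[0,R]$, the characteristic exists up to time $2\xi-R$, no $\hat y_i$ crosses it, and up to that time
\[ |Y_s(w_s)-\xi|\le1,\qquad|Z_s-\xi^2|\le1,\qquad\dist(w_s,\hat S_s)\ge\frac{2\xi-s-1}2 . \]
\item[(b)] For a label $\zeta\in\HH$ with $|\zeta|=R$, $\re\zeta^2\le0$ and $\eta=\im\zeta^2\ge1$, the characteristic exists up to time $0$, and up to that time
\[ |Y_s(w_s)-\zeta|\le\frac{R^{3/4}}\eta,\qquad|Z_s-\zeta^2|\le R^{-1/4},\qquad\im w_s\ge\frac{\eta+|s|R}2 . \]
\end{enumerate}
The same is true, with the same constants, for $Y^{[s_0]}$ with any fixed $s_0$.
\end{proposition}

\subsection{Proof of Theorem~\ref{t2} from Proposition~\ref{prop}}
Let $\tilde Y_s(w)=Y_s(w-s^2/4)-s/2=Y_0^{[s]}(w)$.

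\subsubsection{Tightness and the limiting equation}
Fix $T$, and apply part (b) with $s_0=T$ and $\zeta=Re^{i\pi/4}$. With probability close to one, each $\tilde Y_s$, $|s|\le T$, takes a bounded value at some point of a fixed compact subset of $\HH$. Therefore $\sup_{|s|\le T}|\tilde Y_s(i)|$ is tight.

As long as $|\tilde Y_s(i)|\le H$, we have $W=1+O(\e)$, and the jumps of $\tilde Y$ are $O(\e)$. Moreover, \eqref{sde} and \eqref{br} become
\begin{align*}
d\tilde Y&=\Big(\tilde Y\tilde Y'+\frac{\alpha-1}2\tilde Y''-\frac12+O(\e)\Big)ds+d\tilde M,\\
d\langle\tilde M(w),\tilde M(w')\rangle&=\Big(\alpha\,\partial_w\partial_{w'}\frac{\tilde Y(w)-\tilde Y(w')}{w-w'}+O(\e)\Big)ds .
\end{align*}
Here the errors depend on $H$ and $T$ and are locally uniform off the real axis. We used $J(x)=x^{-2}+O(|\e||x|^{-3})$ and $K(x)=(1-\alpha)x^{-3}+O(|\e||x|^{-4})$.

The drift and the bracket are thus bounded. By \eqref{free} on short time intervals, and by compactness of $\{|Y(i)|\le H\}$, the processes $\tilde Y$ are tight in the Skorokhod space, and their limit points are continuous. Let $\Y$ be the limit along a subsequence.

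Stop at the first time after $-T$ when $|\tilde Y_s(i)|\ge H$. For all but countably many $H$, the stopped processes converge as well. The stopped martingales are bounded, so the martingale identities pass to the limit. Since $\alpha=2/\beta$, we obtain condition (ii) in the filtration of $\Y$, for the moment with local martingales.

\subsubsection{Unit atoms}
By \eqref{log}, $\e^{-1}\log W_s$ is a Nevanlinna function with spectral measure
\[ |\e|^{-1}\mathbf 1_{\hat S_s}(x)\,dx . \]
This is a sum of probability measures, the $i$-th of which lives within $|\e|$ of $\hat y_i$. Also $\e^{-1}\log W_s-Y_s\to0$ wherever $Y_s$ is bounded. Use Skorokhod's representation. Then, almost surely, for every convergent sequence $s_n\to s$,
\begin{equation}\label{vague}
\sum_i\delta_{\hat y_i(s_n)+s_n^2/4}\longrightarrow\text{the spectral measure of }\Y_s\quad\text{vaguely}.
\end{equation}
In particular, that measure is a sum of unit atoms.

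\subsubsection{Behavior at infinity}
Fix $s$. All the estimates in this step are uniform in $s$.

Apply part (a) with $s_0=s$, an integer $R=k$, and $\xi=k/2$. Except with probability $Ce^{-c\sqrt k}$, the function $\Y_s$ has no pole in the open interval with center $k^2/4$ and radius $(k-3)/2$. Consecutive intervals overlap, so they cover a half-line.

Let $\mathcal Q=\{\re w\le0,\ \im w\ge1\}$. Take $w_*=\zeta^2\in\mathcal Q$ with $R=|\zeta|\ge R_0$, and let $\eta=\im w_*$. By part (b), except with probability $Ce^{-c\sqrt R}$, the disc $|w-w_*|\le R^{-1/4}$ contains a point where $|\Y_s-\zeta|\le R^{3/4}/\eta$. By Harnack's inequality, $\im\Y_s\le CR$ on this disc, so $|\Y_s'|\le CR/\eta$ there. Since $\eta\le R^2$, we get $|\Y_s(w)-\sqrt w|\le CR^{3/4}/\eta$ on the whole disc.

The part of $\mathcal Q$ where $k\le|w|^{1/2}\le k+1$ is covered by $O(k^4)$ such discs. A union bound gives a random $\rho\ge1$, with $\PP(\rho>x)\le Ce^{-cx^{1/4}}$, such that all the poles of $\Y_s$ are at most $\rho/2$ and
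\begin{equation}\label{left}
|\Y_s(w)-\sqrt w|\le\frac{C|w|^{3/8}}{\im w},\qquad w\in\mathcal Q,\quad|w|\ge\rho .
\end{equation}

Next suppose that $\re w\ge0$ and $|w|=r\ge\rho$. Every pole $x$ satisfies $|w-x|\ge c|ir-x|$. Hence $|\Y_s'(w)|\le C\im\Y_s(ir)/r$, and integration along the arc gives $|\Y_s(w)|\le C\sqrt r$. So the function $w^{5/8}(\Y_s(w)-\sqrt w)$ grows at most polynomially in $\{\re w\ge0,\ |w|\ge\rho\}$. By \eqref{left}, it is at most $C\rho^{9/8}$ in modulus on the boundary. By the Phragm\'en--Lindel\"of principle, the same bound holds inside.

In $\HH$ we have $\im\sqrt w\ge\im w/(2|w|^{1/2})$, and therefore $|w|^{-5/8}\le C(\im\sqrt w)^{3/4}/\im w$. In $\mathcal Q$ we have $|w|^{3/8}\le C(\im\sqrt w)^{3/4}$. Thus condition (i) holds at every time, with $\mathfrak d=1/4$ and the constant $C\rho^{9/8}$.

Finally, for fixed $w\in\HH$, Harnack's inequality gives $\im\Y_s(w)\le C_w\rho\im\Y_s(i\rho)\le C_w\rho^{3/2}$. The brackets in (ii) therefore have finite expectation, and the local martingales are martingales. By the Huang--Zhang theorem, the poles $\A_j(s)$ of $\Y_s$ form $\A^\beta$.

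\subsubsection{Identification of the rows}
Fix $T$, and apply part (a) with $\xi=R$ large. With probability close to one, $w_s+s^2/4\in[R^2/2,2R^2]$ for $|s|\le T$, and no row crosses $w_s$. The starting point of this characteristic is $z=u+\sigma R$. Since $D\to\infty$, it lies in the same component of $\R\setminus S$ as $u$. So the points $\hat y_i$ to the left of $w_s$ are exactly $\hat y_{i(1)}>\hat y_{i(2)}>\cdots$.

With probability close to one, we also have $\max_{|s|\le T}\A_1(s)<R^2/4$. On this event, \eqref{vague} shows that for large $n$ no point $\hat y_i(s)+s^2/4$ with $|s|\le T$ lies in $[R^2/3,3R^2]$. It also shows that the $j$-th largest of these points below $R^2/3$ tends to $\A_j(s)$, uniformly in $|s|\le T$.

Define $\tilde x_j(s)$ by \eqref{scale} with $N_{\tau(s)}$ in place of $k(s)$. Then $\tilde x_j(s)=\hat y_{i(j)}(s)+s^2/4+O(j|\e|)$. As the subsequence was arbitrary, $\tilde x\Rightarrow\A^\beta$.

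\subsubsection{Return to discrete time}
Define $s^*=s^*(s)$ by $n\tau(s^*)=N_{\tau(s)}$. Then
\begin{equation}\label{star}
\tilde x_j(s)=x_j(s^*)+\frac{s-s^*}\e+\frac{s^2-s^{*2}}4,\qquad s^*-s=\frac Vt\Big(\frac{N_\tau}n-\tau\Big).
\end{equation}
The process $(N_\tau/n-\tau)/(1-\tau)$ is a martingale of variance $\tau/(n(1-\tau))$. By \eqref{par}, both $\tau/t$ and $(1-\tau)/(1-t)$ differ from $1$ by at most $|s|/D$. Doob's inequality and \eqref{par} give, for large $n$,
\[ \E\sup_{|s|\le T+1}|s^*-s|^2\le C\e^2/D^2 . \]
One step of the chain takes $s$-time $V/(nt)=o(\e)$, and $N_\tau$ visits every integer in $[0,n]$. So, with probability tending to one, each $s\in[-T,T]$ has a companion $s'=s+o(\e)$ with $N_{\tau(s')}=k(s)$, uniformly in $s$. Then $x_j(s)=\tilde x_j(s')+o(1)$. Since the limit is continuous, $x\Rightarrow\A^\beta$. \qed

\subsection{Proof of Corollary~\ref{cor}}
Start the chain from $\lambda$ with law $\PP_n^\alpha$, where $n=m^3$. After $n-m+k$ steps it is $\Lambda^m(k)$. With probability tending to one, the first row and the first column of $\lambda$ are at most $C\sqrt n$ \cite{Fu}. It suffices to treat an arbitrary deterministic sequence with this property.

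Choose $u>\alpha\lambda_1$ so that $nt=n-m$. In \eqref{pf}, all the poles are $O(m^{3/2})$. Up to factors $1+O(1/m)$, we therefore have
\[ u=n\sqrt{\alpha/m},\qquad F(u)=L=u,\qquad|F''(u)|=2\alpha n/u^3 . \]
Also $u-L=t\sum_ir_i\big(u(u-y_i)^{-2}+(u-y_i)^{-1}\big)$. With the same relative errors,
\[ u-L=2\sqrt{\alpha m},\qquad\e=1/D=(\alpha m)^{-1/6},\qquad nt/V=\alpha^{-1/6}m^{5/6}. \]
Thus $D\to\infty$, and \eqref{H} holds by \eqref{theta}. For $k$ as in the corollary,
\[ 2\sqrt{\alpha(m-k)}=2\sqrt{\alpha m}-s(\alpha m)^{1/3}-\tfrac14s^2(\alpha m)^{1/6}+O(1). \]
The process in the corollary therefore differs from \eqref{scale} by $o(1)$, after a time change $s\mapsto s(1+O(1/m))$. \qed

\section{The main technical statement}\label{s:tech}

Set $I_k(w)=\int|w-y|^{-k}\mu_s(dy)$. For $|x|\ge4(1+\alpha)|\e|$ and $k\le3$,
\begin{equation}\label{JK}
|J^{(k)}(x)|\le C|x|^{-2-k},\qquad|K^{(k)}(x)|\le C|x|^{-3-k}.
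\end{equation}

\subsection{Distance to the rows}

\begin{lemma}\label{l:dist}
Let $w\in\R\setminus\hat S_s$ and $\kappa=\dist(w,\hat S_s)$. Then, at the point $w$,
\[ W\le|\e|\kappa Y'+\tfrac12|\e|\kappa^2|Y''|+\tfrac16\kappa^3(\kappa+|\e|)Y''' . \]
\end{lemma}

\begin{proof}
In the original variable, the claim is that for any diagram, any real $z\notin S$, and $h=\dist(z,S)$,
\[ F(z)\le hF'(z)+\tfrac12h^2|F''(z)|+h^3(h+1)\sum_i\frac{r_i}{(z-y_i)^4}. \]

Suppose that $x=z-h\in S$. Then $x$ is the right end of a component of $S$, so $F(x)=0$. By \eqref{pf},
\[ 0=F(z)-hF'(z)+\tfrac12h^2F''(z)-h^3\sum_i\frac{r_i}{(z-y_i)^4}\cdot\frac{z-y_i}{x-y_i}. \]
Every pole satisfies $y_i\le x-1$ or $y_i>z$. In both cases the last ratio is at most $1+h$, which proves the claim.

Otherwise $z+h=y_k$ for some $k$. Let $g(x)=F(x)(x-y_k)/(x-y_k-1)$. As in \eqref{log}, $g$ is positive and increasing on $[z,y_k]$. Hence $r_k=g(y_k)\ge g(z)=F(z)h/(h+1)$, and the term $i=k$ alone proves the claim.
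\end{proof}

\subsection{Almost conserved quantities}
Along a characteristic, evaluate $Y$ and its derivatives at $w_s$. By \eqref{sde},
\begin{equation}\label{jet}
\begin{aligned}
dY&=dE_0,&dY'&=(Y')^2ds+dE_1,\\
dY''&=3Y'Y''ds+dE_2,\qquad&dY'''&=\big(4Y'Y'''+3(Y'')^2\big)ds+dE_3 .
\end{aligned}
\end{equation}
Here $dE_k$ is the sum of $B^{(k)}ds$ and the compensated jumps of $Y^{(k)}$. Also $dZ=s\,dE_0$. Define
\[ P=1/Y',\qquad Q_2=-P^3Y'',\qquad Q_3=P^4Y''',\qquad\mathbf X=(Y,\ Z,\ P+s,\ Q_2,\ Q_3). \]
The terms of \eqref{jet} other than the $dE_k$ contribute nothing to the first four coordinates of $d\mathbf X$. They contribute $3Q_2^2P^{-2}ds$ to the fifth.

To find the initial value of $\mathbf X$, expand \eqref{pf} at $u$. This gives
\[ Y_{-V}(V\xi)=\xi-\frac{\Phi(\xi)}V,\qquad
\Phi(\xi)=\xi^2-\frac{\sigma^4\xi^3}{F(u)}\sum_i\frac{r_i}{(u-y_i)^3(u-y_i+\sigma\xi)} . \]
For $|\xi|\le D/2$ we have $|\Phi(\xi)-\xi^2|\le\Theta|\xi|^3/3$. Under \eqref{H}, therefore, $\Phi\to\xi^2$ locally uniformly, together with its derivatives. Since $V\to\infty$,
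\begin{equation}\label{init}
\mathbf X_{-V}=(\xi,\ \xi^2,\ 2\xi,\ 2,\ \Theta)+o(1).
\end{equation}
For $\xi=0$ this holds exactly, without any assumption.

\subsection{Real characteristics}

\begin{lemma}\label{l:real}
Fix $R\ge R_0$ and $\xi\in[0,R]$. Assume either \eqref{H}, or that $\xi=0$, $\e\to0$, $V\to\infty$ and $\Theta\le12$. Let $\theta$ be the first time when a coordinate of $\mathbf X_s-(\xi,\xi^2,2\xi,2,\Theta)$ is at least $1$ in modulus, and write $p=2\xi-s$.

For large $n$, as long as $s<\theta$ and $p\ge R$, the characteristic exists, no $\hat y_i$ crosses it, and
\begin{equation}\label{apr}
\tfrac12\le W\le2,\qquad\dist(w_s,\hat S_s)\ge\frac P2,\qquad I_3\le Cp^{-5/2},\qquad I_k\le Cp^{-k}\quad(4\le k\le6).
\end{equation}
Moreover, $\PP(\theta\le2\xi-R)\le Ce^{-cR}$.
\end{lemma}

\begin{proof}
Before $\theta$ we have $|Y|\le R+1$, $|P-p|\le1$, $|Y''|\le3P^{-3}$ and $0\le Y'''\le13P^{-4}$. In particular $W=1+o(1)$. If the distance $\kappa$ were at most $P/2$, Lemma~\ref{l:dist} would give $W\le13/96+o(1)$. Hence $\kappa\ge P/2$.

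The rows move by jumps of size $\alpha|\e|$ and continuously in between. They can therefore neither reach nor cross the characteristic, and the latter continues. Next, $I_2\le Y'$ and $I_4=Y'''/6$. The Cauchy--Schwarz inequality bounds $I_3$, and $\kappa\ge P/2$ bounds $I_5$ and $I_6$. This proves \eqref{apr}.

Since $W'=\e Y'$, we have $|W^{(k)}|\le Cp^{-k}$ for $k\le3$. Apply the Leibniz rule to \eqref{jump} and \eqref{sde}, using \eqref{JK} and \eqref{apr}. For $k\le3$ we obtain
\begin{equation}\label{err}
|B^{(k)}|\le Cp^{-k-5/2},\qquad|\Delta Y^{(k)}|\le C|\e|\,p^{-k}(w_s-y)^{-2},
\end{equation}
where $y$ is the atom that jumps.

Regard each coordinate of $\mathbf X$ as a function of $Y,\dots,Y'''$. Its first derivative in $Y^{(k)}$ is $O(p^{k+1})$; for $Z$ we use $|s|\le3p$. Its second derivative in $Y^{(k)}$ and $Y^{(l)}$ is $O(p^{k+l+2})$. By \eqref{err}, a jump changes $pY'$, $p^3Y''$ and $p^4Y'''$ by $O(\e)$, so these bounds remain valid along a jump.

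Consequently, a jump changes $\mathbf X$ by $O(|\e|p(w_s-y)^{-2})=O(\e)$. The remainder after the linear term in Taylor's formula is $O(\e^2p^2(w_s-y)^{-4})$. The jump rates are $\mu_s(dy)/(\alpha\e^2)$. Hence the compensator of the remainders and the brackets of the martingale part of $\mathbf X$ both have density $O(p^2I_4)=O(p^{-2})$. By \eqref{err}, the terms $B^{(k)}$ contribute a drift $O(p^{-3/2})$. The only other drift is $3Q_2^2P^{-2}=O(p^{-2})$.

Integrate over $p\ge R$. Up to time $\min(\theta,2\xi-R)$, the total drift is at most $CR^{-1/2}$ and the brackets are at most $C/R$. Take $R_0$ large. By \eqref{init}, the event $\theta\le2\xi-R$ forces one of the five martingales to reach $1/2$ in modulus. Inequality \eqref{free} finishes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop}}
Part (a) is contained in Lemma~\ref{l:real}.

For part (b), write $v=-s\ge0$, and let $w_s^0$ be the real characteristic with label $0$. Stop when $|Y_s(w_s)-\zeta|\ge R^{3/4}/\eta$ or $|Z_s-\zeta^2|\ge R^{-1/4}$. Stop also at the time $\theta$ of $w^0$, if $\theta\le-R$; this has probability at most $Ce^{-cR}$.

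Before the stopping time, $|Y|\le2R$ and $W=1+o(1)$. Since $w_s=Z+vY$ and $\im\zeta\ge R/\sqrt2$, we have $\im w_s\ge(\eta+vR)/2$. In particular the characteristic stays in $\HH$. From $I_2\le\im Y/\im w_s$ we get
\[ I_3(w_s)\le\frac{CR}{(\eta+vR)^2},\qquad I_4(w_s)\le\frac{CR}{(\eta+vR)^3}. \]
We use these bounds for $v\le R$.

For $v\ge R$ we have $|w_s|\le3vR$ and $|w^0_s|\le v+1$. Hence $|w_s-w_s^0|\le8\im w_s$, and so $|w_s^0-y|\le9|w_s-y|$ for every real $y$. By \eqref{apr},
\[ I_3(w_s)\le Cv^{-5/2},\qquad I_4(w_s)\le Cv^{-4}. \]
Integrating up to the stopping time, we obtain
\begin{align*}
\int I_3\,dv&\le C(\eta^{-1}+R^{-3/2}),&\int I_4\,dv&\le C(\eta^{-2}+R^{-3}),\\
\int vI_3\,dv&\le CR^{-1/2},&\int v^2I_4\,dv&\le CR^{-1}.
\end{align*}

Recall that $dY=dE_0$ and $dZ=-v\,dE_0$. The drift of $E_0$ has density $O(I_3)$, and the brackets of its real and imaginary parts have density $O(I_4)$. Measure $Y$ in units of $R^{3/4}/\eta$ and $Z$ in units of $R^{-1/4}$. Since $\eta\le R^2$, both processes then have total drift at most $CR^{-1/4}$ and brackets at most $CR^{-1/2}$. For fixed $R$, their jumps and their initial deviations from $\zeta$ and $\zeta^2$ tend to zero. By \eqref{free}, the probability of stopping by time $0$ is at most $Ce^{-c\sqrt R}$.

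It remains to consider the shift \eqref{gal}. It preserves \eqref{jump}, \eqref{sde} and Lemma~\ref{l:dist}, with $W$ and $\mu$ translated accordingly. It replaces the starting time by $-V-s_0$, and the relation $W=1+\e Y$ by $W=1+\e s_0/2+\e Y$. Neither change affects the estimates. Finally, it maps $(Y,Z,P+s)$ to
\[ \big(Y-s_0/2,\ \ Z-s_0Y+s_0^2/4,\ \ P+s-s_0\big) \]
and preserves $Q_2$ and $Q_3$. So \eqref{init} holds with the new labels. \qed

\section{Necessity in Theorem~\ref{t1}}\label{s:nec}

Let $u>\alpha\lambda_1$. Suppose that $x\Rightarrow\A^\beta$, but $D$ is bounded along a subsequence, to which we pass. We show that at early times the first row stays above a straight line, which is incompatible with the parabola in \eqref{scale}.

\subsection{The parameters}
First, $\e\to0$. The jumps of $x_1$ have size at least $\alpha\e$. If $\e$ stayed away from zero along a subsequence, continuity of the limit would rule out jumps on compact intervals. This would give $\A_1(s)+\A_1(-s)-2\A_1(0)=s^2/2$ for all $s$, contrary to stationarity.

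Second, $V\to\infty$. Otherwise, along a subsequence, some fixed $s$ is less than $-V$, and then $x_1(s)-x_1(s-1)=1/\e+O(1)\to\infty$.

Third, apply Lemma~\ref{l:dist} at $s=-V$, $w=0$, where $\kappa=VD$. Together with \eqref{theta}, it gives
\[ 1\le\e D+\e D^2/V+D^2(D+\e/V). \]
Thus $D\ge1/2$ and $\Theta\le12$ for large $n$, and Lemma~\ref{l:real} applies with $\xi=0$. Fix $R$ so large that $\PP(\theta\le-R)\le0.1$.

\subsection{The first row}
Let $X=w_s-\hat y_1(s)$, so that $\kappa=X-\e$. Write
\[ W_s(w)=\frac{w-\hat y_1-\e}{w-\hat y_1}\,g(w). \]
Up to a positive factor and a shift of the argument, $g$ is the function $F$ of the diagram with its first row deleted. By \eqref{pf}, $g$ is concave on $[\hat y_1,\infty)$. Also $\mu_s(\{\hat y_1\})=g(\hat y_1)$.

The point $\hat y_1$ moves with velocity $1/\e$, and jumps by $-\alpha\e$ at rate $g(\hat y_1)/(\alpha\e^2)$. The characteristic has velocity $(1-W)/\e$. Hence the drift of $X$ is $(g(\hat y_1)-W)/\e$. At the point $w_s$,
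\[ g=\frac{WX}\kappa,\qquad g'=\frac{\e Y'X}\kappa-\frac{\e W}{\kappa^2},\qquad g(\hat y_1)\le g-Xg' . \]
Before $\min(\theta,-R)$, the drift of $X$ is therefore at most
\[ \frac W\kappa+\frac{WX}{\kappa^2}-\frac{X^2Y'}\kappa\le\frac CP-\frac XP . \]
Since $|s|-1\le P\le|s|+1$, the nonnegative process $U=X/(1+|s|)$ has drift at most $C/s^2$. Initially $U=(VD+\e)/(V+1)\le D+1$.

Fix $v\ge R$. Below, $C_1,C_2,\dots$ may depend on the bound for $D$, but not on $v$. We have shown that $\E\,U_{\min(\theta,-v)}\le C_1$. On the event $\theta>-v$ we also have $w_{-v}\ge-1-v$. By Markov's inequality, with probability at least $0.8$,
\[ \tilde x_1(-v)\ge v^2/4-C_2v . \]
At $s=-v$, formulas \eqref{star} and \eqref{par} give $\E|s^*-s|^2\le\alpha\e^2D^{-2}(1+v/D)$. So $|s^*+v|\le C_3\e\sqrt v$ with probability at least $0.9$. Use \eqref{star} once more and let $n\to\infty$, to obtain
\[ \PP\big(\A_1(-v)\ge v^2/4-C_4v\big)\ge0.7 . \]
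For large $v$, this contradicts the stationarity of $\A_1$. \qed

\section{Concluding remarks}

\subsection{The converse at other edges}
The converse in Theorem~\ref{t1} refers to the normalization \eqref{scale}, and its proof uses the absence of rows to the right of the characteristic. We have not proved that \eqref{H} is necessary on the other arcs of the boundary.

\subsection{The critical window}
Suppose that $u>\alpha\lambda_1$, $\e\to0$, $V\to\infty$, and $D$ has a finite limit. Section~\ref{s:nec} then suggests a limit in which some lines are asymptotically straight in the distant past. This would be a dynamical, general-$\beta$ form of the transition of Baik, Ben Arous and P\'ech\'e \cite{BBP}. To identify it by the present method, one would need a version of the Huang--Zhang theorem with a different condition at infinity.

\subsection{The setting of Borodin and Olshanski}
In \cite{BO}, Plancherel diagrams with $\alpha=1$ may both grow and decay. We have treated only decay. It is natural to ask whether a criterion like that of Theorem~\ref{t1} holds for the Jack analogue of those dynamics, started from an arbitrary diagram.

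\end{document}
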